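\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}
\def\C{\mathbb C}
\def\Om{\Omega}
\def\di{\partial}
\def\dib{\bar\partial}
\def\tr{\operatorname{tr}}
\def\Ker{\operatorname{Ker}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\W{\mathcal W}
\def\eps{\varepsilon}
\begin{document}
\title[Compact real analytic $q$-convex boundaries]{Subellipticity on compact real analytic $q$-convex boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om\subset\C^n$ be a bounded domain with real analytic boundary whose Levi form has nonnegative trace on complex $q$-planes, for some smooth Hermitian metric. We prove that the $\dib$-Neumann problem on $\Om$ is subelliptic in every degree $k\ge q$. For $q=1$ this is the theorem of Kohn and Diederich--Forn\ae ss. For $q>1$ it cannot be reached by excluding complex $q$-manifolds from the boundary: an example shows that the local criterion stated by Pinton and Zampieri fails, because pseudoconcave CR manifolds also obstruct the estimate. We eliminate all obstructions at once, by proving a maximum principle on the set where the Kohn algorithm stops. The principle holds at the singular points of this set as well.

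\noindent 32W05, 32F10, 32T25, 32V40
\end{abstract}
\maketitle

\section{Null manifolds in the boundary and subelliptic estimates on $q$-forms}

Let $\Om=\{r<0\}$ be a domain in $\C^n$, with $r$ real analytic and $\di r\ne0$ on $b\Om$, and let $1\le q\le n-1$. Fix a smooth Hermitian metric. We write $H$ for the Levi form $\di\dib r|_{T^{1,0}b\Om}$, $\Lambda$ for the corresponding selfadjoint endomorphism, and $\tr_P$ for the trace of a Hermitian form on a complex subspace $P$. Following Ho \cite{H91}, the boundary is called \emph{$q$-convex} if
\begin{equation}\label{convex}
\tr_PH\ge0\qquad\text{for every $q$-plane }P\subset T^{1,0}b\Om .
\end{equation}
In this case
\begin{equation}\label{iso}
\text{a subspace of dimension $\ge q$ on which $H$ vanishes lies in $\Ker H$.}
\end{equation}
Indeed, each of its $q$-planes minimizes the trace and is therefore invariant under $\Lambda$.

A real analytic submanifold $V\subset b\Om$ will be called a \emph{null manifold} if
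\[
\dim_\C\,(T^{1,0}_zV\cap\Ker H)\ge q\qquad\text{for all }z\in V.
\]
In Kohn's terminology, $V$ has holomorphic dimension at least $q$. We denote by $B$ the closure of the union of all null manifolds.

For pseudoconvex boundaries, Kohn \cite{K79} proved a subelliptic estimate on $q$-forms at the points outside $B$. Diederich and Forn\ae ss \cite{DF78} showed that null manifolds then force complex manifolds into $b\Om$ (see also \cite{BF81}), and that a compact real analytic subset of $\C^n$ contains no complex curve. Hence every bounded pseudoconvex domain with real analytic boundary is subelliptic. Without pseudoconvexity, sufficient conditions for subellipticity are given in \cite{H91} and \cite{KZ11}.

Pinton and Zampieri \cite{PZ} proposed to carry the argument of Kohn and Diederich--Forn\ae ss over to $q$-convex boundaries. However, the passage from null manifolds to complex manifolds fails for $q>1$, and so does the resulting local criterion (Example~\ref{ex1}). We shall prove that bounded domains are nevertheless always subelliptic. The reason is the following property of $B$.

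\begin{Thm}\label{max}
Let $b\Om$ be real analytic and $q$-convex, and let $z_o\in B$. Let $\psi$ be a smooth real function with $\tr_P\di\dib\psi>0$ for every $q$-plane $P\subset\Ker H_{z_o}$. Then $\psi|_B$ does not have a local maximum at $z_o$.
\end{Thm}

The proof is given in Section~\ref{s2}. The choice $\psi=|z|^2$ yields

\begin{Cor}\label{empty}
A compact real analytic $q$-convex boundary in $\C^n$ contains no null manifold.
\end{Cor}

Null manifolds are detected by minors. Let $f=(f_1,\dots,f_m)$ be real valued analytic germs at $z_o\in b\Om$, and put $Z_{ab}=r_{z_a}\di_{z_b}-r_{z_b}\di_{z_a}$. Let $\mathcal A_f$ be the matrix whose rows are the $(1,0)$-forms $\di r$, $\di f_i$ and $\di\dib r(\cdot,\bar Z_{ab})$. Let $\Delta_f$ be the sum of the squared moduli of its minors of order $n-q+1$. This function is real analytic, and on $b\Om$
\begin{equation}\label{minor}
\Delta_f=0\iff\dim_\C\,(\Ker H\cap\Ker\di f)\ge q .
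\end{equation}
The next lemma goes back to \cite{K79}.

\begin{Lem}\label{stop}
Let $f$ generate a proper ideal $J$ of real analytic germs at $z_o$. Assume that $J$ contains $r$, $\Delta_f$, and every germ that vanishes on the zero set $V$ of $J$. Let $V_0$ be an irreducible component of $V$, of dimension $D$. Then near $z_o$ there is an analytic set $\Sigma\subset V_0$ of dimension less than $D$ such that $z_o\in\overline{V_0\setminus\Sigma}$ and, near each point of $V_0\setminus\Sigma$, the set $V$ coincides with $V_0$ and is a null manifold of dimension $D$.
\end{Lem}

\begin{proof}
The $f_i$ generate the ideal of the complexification $V^c$ of $V$ in $\C^{2n}$ \cite[Ch.~V]{N66}. Hence their differentials span the conormal space at the regular points of $V^c$ near $z_o$. Put $\Sigma=V_0\cap\operatorname{Sing}V^c$. The complexification of $V_0$ is an irreducible component of $V^c$, of dimension $D$. So $\dim\Sigma<D$, and the germs $\Sigma$ and $V_0$ differ. On $V_0\setminus\Sigma$ we have $T^{1,0}V=\Ker\di f$, and \eqref{minor} applies.
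\end{proof}

We turn to the estimates. Let $L_1,\dots,L_n$ be an orthonormal frame of $(1,0)$-fields near $z_o$ with $L_jr=0$ for $j<n$, and extend $\Lambda$ off $b\Om$ by means of the level sets of $r$. Fix $k$ with $q\le k\le n-1$; the problem in degree $n$ is elliptic. Let $u$ be a $(0,k)$-form in the domain of $\dib^*$, smooth on $\bar\Om$ and supported near $z_o$. Its coefficients $u_J$ vanish on $b\Om$ when $n\in J$. For $|K|=k-1$ put $u_K=\sum_{j<n}u_{jK}L_j$. We write $|||\cdot|||_\eps$ for the tangential Sobolev norm, and
\[
Q(u)=\|\dib u\|^2+\|\dib^*u\|^2+\|u\|^2 .
\]
The Levi form itself is proposed as a multiplier in \cite{PZ}; cf.\ \cite{H91}. A power of it suffices for us.

\begin{Pro}\label{rows}
If $b\Om$ is $q$-convex, then
\begin{gather}
\sum_{j,J}\|\bar L_ju_J\|^2\lesssim Q(u),\label{basic}\\
|||ru|||_{1/2}^2+{\sum_K}'\Big(|||u_{nK}|||^2_{1/2}+|||\Lambda^5u_K|||^2_{1/2}\Big)\lesssim Q(u).\label{half}
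\end{gather}
\end{Pro}

\begin{proof}
The Morrey--Kohn--H\"ormander formula \cite[\S3.1]{Ho65} gives
\begin{equation}\label{MKH}
\sum_{j,J}\|\bar L_ju_J\|^2+\int_{b\Om}{\sum_K}'H(u_K,\bar u_K)\,dS\lesssim Q(u)
\end{equation}
as soon as the boundary integrand is nonnegative. In an eigenbasis of $\Lambda$ this integrand is $\sum'_J\lambda_J|u_J|^2$, where $\lambda_J=\sum_{j\in J}\lambda_j$. By \eqref{convex}, $\lambda_J\ge0$. This proves \eqref{basic}.

The numbers $\lambda_J$ may vanish through cancellation, so we need a separate bound for $\mu=\max_j\max(-\lambda_j,0)$. Let $X$ be a combination of $L_1,\dots,L_{n-1}$ with $C^2$ coefficients, and let $h$ be a smooth function supported near $z_o$. Integration by parts gives
\[
\|Xh\|^2=\|\bar Xh\|^2+\int_{b\Om}H(X,\bar X)|h|^2\,dS+O\Big(\|h\|^2+\sum_j\|\bar L_jh\|^2\Big),
\]
with $dS$ suitably normalized. Let $\phi(t)=\min(t,0)^4$. Since $\phi$ is $C^3$, the endomorphism $\phi(\Lambda)$ is $C^2$. We apply the formula to $X_a=\phi(\Lambda)L_a$, $a<n$, and to $h=u_J$. As $\sum_aH(X_a,\bar X_a)\le-\mu^9$, we get from \eqref{basic}
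\begin{equation}\label{neg}
\int_{b\Om}\mu^9|u|^2\,dS\lesssim Q(u).
\end{equation}
For $j\in J$ we have $|\lambda_j|\le\lambda_J+k\mu$, and hence $\lambda_j^{10}\lesssim\lambda_J+\mu^9$. Therefore \eqref{MKH} and \eqref{neg} bound $\int_{b\Om}|\Lambda^5u_K|^2\,dS$ by $Q(u)$. Now use the inequality \cite[Theorem 2.4.5]{FK72}
\[
|||h|||^2_{1/2}\lesssim\sum_j\|\bar L_jh\|^2+\|h\|^2+\int_{b\Om}|h|^2\,dS,
\]
which holds on any smooth boundary. Applied to the components of $ru$, $u_{nK}$ and $\Lambda^5u_K$, it yields \eqref{half}.
\end{proof}

A smooth germ $f$ at $z_o$ is a \emph{multiplier} if $|||fu|||^2_\eps\lesssim Q(u)$ for some $\eps>0$ and all $u$ supported close enough to $z_o$. A $(1,0)$-form $\sigma$ is a \emph{row multiplier} if the same estimate holds with the functions $\sum_j\sigma(L_j)u_{jK}$ in place of $fu$. We use Kohn's rules \cite[Proposition 4.7]{K79}:
\begin{itemize}
\item[(a)] the multipliers form an ideal, and if $|f|^N\lesssim|g|$ for a multiplier $g$, then $f$ is a multiplier;
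\item[(b)] the coefficients of the wedge product of $n-k+1$ row multipliers are multipliers;
\item[(c)] if $f$ is a multiplier, then $\di f$ is a row multiplier.
\end{itemize}
Rules (a) and (b) do not involve the Levi form. Rule (c) requires only \eqref{basic}. To see this, let $f$ have order $\eps\le1$ and write
\[
v_K:=\sum_j(L_jf)u_{jK}=\sum_jL_j(fu_{jK})-f\sum_jL_ju_{jK}.
\]
Pair this with $Sv_K$, where $S$ is a tangential operator of order $\eps$. The last sum is a component of $-\dib^*u$ up to $O(|u|)$, so the last term contributes $O\big(Q(u)^{1/2}(|||fu|||_\eps+\|u\|)\big)$. The other terms are integrated by parts, with no boundary integral because $u_{nK}|_{b\Om}=0$. They contribute $O\big(|||fu|||_\eps(\|u\|+\sum\|\bar L_ju_J\|)\big)$. Thus $|||v_K|||^2_{\eps/2}\lesssim Q(u)$.

We come to our main result.

\begin{Thm}\label{sub}
Let $\Om\subset\C^n$ be a bounded domain whose boundary is real analytic and $q$-convex. Then there is $\eps>0$ such that, for every $k\ge q$,
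\[
\|u\|^2_\eps\lesssim\|\dib u\|^2+\|\dib^*u\|^2+\|u\|^2
\]
for all $(0,k)$-forms $u$ which are smooth on $\bar\Om$ and belong to the domain of $\dib^*$.
\end{Thm}

\begin{proof}
Fix $z_o\in b\Om$, and let $J$ be the ideal of real valued analytic multipliers at $z_o$, with generators $f=(f_1,\dots,f_m)$. It contains $r$ by \eqref{half}. By (a) and the \L ojasiewicz inequality, it contains every germ vanishing on its zero set.

We claim that $\Delta_f\in J$. Let $\mathcal A'$ be the matrix whose rows are $\di r$, the $\di f_i$, and the components of $v\mapsto\Lambda^5v'$, where $v'$ is the part of $v$ orthogonal to $L_n$. By \eqref{half} and (c), these are row multipliers. Let $\Delta'$ be the sum of the squared moduli of the minors of $\mathcal A'$ of order $n-q+1$. By (b), $\Delta'$ is a multiplier. Since $|\Lambda v'|^5\le|\Lambda^5v'|\,|v'|^4$, we have $|\mathcal A_fv|^5\lesssim|\mathcal A'v|$ for unit vectors $v$. Let $s$ and $s'$ be the $q$-th smallest singular values of $\mathcal A_f$ and $\mathcal A'$. The min-max principle gives $s^5\lesssim s'$. Moreover $\Delta_f\lesssim s^2$ and $(s')^{2(n-q+1)}\lesssim\Delta'$. Hence $\Delta_f^{5(n-q+1)}\lesssim\Delta'$, and the claim follows from (a).

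If $J$ were proper, Lemma~\ref{stop} would produce a null manifold, contrary to Corollary~\ref{empty}. So $1\in J$. As usual, the tangential norm can be replaced by the full Sobolev norm because $b\Om$ is noncharacteristic \cite{K79}. Interior ellipticity and a partition of unity complete the proof.
\end{proof}

The weighted form of \eqref{MKH}, with weight $e^{-t|z|^2}$ and $t$ large, shows that the $L^2$ cohomology of $\Om$ vanishes in degrees $k\ge q$. The regularity theory of \cite{KN65} then gives

\begin{Cor}
Under the hypotheses of Theorem~\ref{sub}, for $k\ge q$ the $\dib$-Neumann operator $N_k$ exists, is compact, and gains $2\eps$ derivatives locally up to the boundary. The canonical solution of $\dib v=u$ is smooth wherever the closed $(0,k)$-form $u$ is. The Bergman projection on $(0,q-1)$-forms preserves $C^\infty(\bar\Om)$.
\end{Cor}

Theorem~\ref{max} is local. So Theorem~\ref{sub} also holds for a relatively compact domain in a Hermitian manifold, provided some function has a complex Hessian of positive trace on the $q$-planes along $b\Om$. The argument gives no explicit value of $\eps$. It also does not reach the weaker hypothesis that $H$ has at most $q-1$ negative eigenvalues.

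\begin{Exa}\label{ex1}
Compactness cannot be replaced by the absence of complex $q$-manifolds. In $\C^4$ put
\[
\rho=\Im z_3+|z_1|^2-|z_2|^2,\qquad r=\Re w+\rho^4,
\]
and declare $dz_1,dz_2,\di\rho,\di r$ to be orthonormal. The eigenvalues of $\Lambda$ are $4\rho^3$, $-4\rho^3$ and $12\rho^2$, so $b\Om$ is $2$-convex near $0$. By \eqref{iso}, a complex surface in $b\Om$ near $0$ would lie in $\{\rho=0\}$. It would then project to a complex surface in a Levi nondegenerate hypersurface of $\C^3$, which is impossible.

Let $L_1,L_2$ be the first two fields of the dual frame; they annihilate $w$. For a cutoff function $\chi$ equal to $1$ near $0$, put
\[
u_\tau=\chi e^{\tau w}\,d\bar z_1\wedge d\bar z_2 .
\]
These forms are in the domain of $\dib^*$, and $|\dib u_\tau|+|\dib^*u_\tau|\lesssim|e^{\tau w}|$ on the support of $\chi$. Since $|e^{\tau w}|=e^{\tau r-\tau\rho^4}$, both $Q(u_\tau)$ and $\|u_\tau\|^2$ are comparable to $\tau^{-5/4}$. But $u_\tau/\|u_\tau\|\to0$ weakly as $\tau\to+\infty$. Hence there is no subelliptic estimate on $2$-forms at $0$.

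The obstruction is the manifold $\{w=\rho=0\}$. It is complex tangential and of finite bracket type, and yet its complexification $\{w=0\}$ has contact of order only $4$ with $b\Om$. Thus Theorems 1.1 and 1.4 of \cite{PZ} do not hold as stated.
\end{Exa}

\begin{Exa}
In $\C^3$ let $r=|w|^2+\varphi(z)-1$, with $\varphi=|z_1|^4-|z_1z_2|^2+|z_2|^4$. Use the metric $|dz|^2+\delta|dw|^2$, with $\delta$ so small that $\di\dib\varphi\le\delta^{-1}|dz|^2$ on $\bar\Om$. The full trace of $\di\dib r$ is $3|z|^2+\delta^{-1}$, and its value on the unit normal is at most $\delta^{-1}$. So $b\Om$ is $2$-convex, and Theorem~\ref{sub} applies in degree $2$. The Levi form vanishes on the circle $z=0$, and it has a negative eigenvalue where $z_1=0$, $z_2\ne0$.
\end{Exa}

\section{Proof of Theorem~\ref{max}}\label{s2}

Let $S$ be a CR submanifold of a complex manifold, with a Hermitian metric on $T^{1,0}S$. We call $S$ \emph{trace-free} if $\tr_{T^{1,0}S}\di\dib f=0$ for every smooth real $f$ vanishing on $S$. This is a form of the essential pseudoconcavity of Hill and Nacinovich \cite{HN00}. By Cartan's formula it is equivalent to the intrinsic condition
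\begin{equation}\label{tf}
\sum_a[L_a,\bar L_a]\in T^{1,0}S\oplus T^{0,1}S
\end{equation}
for an orthonormal frame $L_a$ of $T^{1,0}S$. If $S$ is trace-free, then
\begin{equation}\label{smooth}
\tr_{T^{1,0}S}\di\dib\psi\le0\qquad\text{at every local maximum of }\psi|_S .
\end{equation}
Indeed, $\psi$ differs by a function vanishing on $S$ from its composition with a local retraction onto $S$, and this composition has a local maximum in the ambient space.

We first show that $q$-convexity forces condition \eqref{tf}. We then extend \eqref{smooth} to the singular points of real analytic sets, which is the main step. The first lemma uses the expansion along a complex tangential manifold from \cite{DF78} and \cite{PZ}. Its second alternative is the case that is missing in \cite{PZ}.

\begin{Lem}\label{dich}
Let $b\Om$ be real analytic and $q$-convex. Let $M\subset b\Om$ be a germ of real analytic CR manifold with $TM\subset T^\C b\Om$, of finite bracket type and of CR dimension at least $q$. Let $\W$ be its intrinsic complexification. Then either $\W\subset b\Om$, or $M$ has CR dimension $q$ and is trace-free.
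\end{Lem}

\begin{proof}
Suppose that $\varphi=r|_\W$ is not identically zero. A pair $(z,P)$ consisting of a point and a $q$-plane is within distance $O(|r|+\|\di r|_P\|)$ of a pair to which \eqref{convex} applies. Hence
\begin{equation}\label{ineq}
\tr_P\di\dib\varphi\ge-C\big(|\varphi|+\|\di\varphi|_P\|\big)\qquad\text{for all $q$-planes }P\subset T^{1,0}\W .
\end{equation}
Take real analytic coordinates $(x,y)$ on $\W$ with $M=\{y=0\}$, $y=(y_1,\dots,y_c)$. The forms $\di y_j$ are independent because $M$ is generic in $\W$. Since $T\W|_M\subset T^\C b\Om$, we have
\[
\varphi=G(x,y)+G'(x,y)+O(|y|^{m+2}),\qquad m\ge2,
\]
where $G\not\equiv0$ and $G'$ are homogeneous in $y$ of degrees $m$ and $m+1$.

By continuity it suffices to work on a dense open subset of $M$. We may thus assume that the space of vectors $e$ with $e\cdot\nabla_yG(x,\cdot)\equiv0$ has constant dimension $c-l$, where $l\ge1$. After a linear change of $y$ depending on $x$, the polynomial $G$ involves only $y_1,\dots,y_l$, and $G_{y_1},\dots,G_{y_l}$ are linearly independent polynomials for each $x$.

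The order $m$ is even. To see this, apply \eqref{ineq} to a plane spanned by $q-1$ vectors of $\Ker\di y$ and one vector $N$ orthogonal to $\Ker\di y$. The terms of order $m-2$ give
\[
\sum_{i,j}G_{y_iy_j}\,\di y_i(N)\,\overline{\di y_j(N)}\ge0 .
\]
So the Hessian of $G$ in $y$ is nonnegative. If $m$ were odd, this Hessian would be odd in $y$ and hence zero, forcing $G=0$.

Now let $\mathcal D=\bigcap_{j\le l}\Ker\di y_j\subset T^{1,0}\W$. On $\mathcal D$ we have $\di\varphi=O(|y|^m)$ and $\di\dib\varphi=\mathcal H+O(|y|^m)$, where
\[
\mathcal H=\sum_{j\le l}G_{y_j}\,\di\dib y_j+\sum_{i,j>l}G'_{y_iy_j}\,\di y_i\otimes\overline{\di y_j}.
\]
We evaluate the forms $\di\dib y_j$ and $\di y_j$ at $(x,0)$, so that $\mathcal H$ is homogeneous of degree $m-1$ in $y$. By \eqref{ineq}, $\tr_P\mathcal H\ge0$ for every $q$-plane $P\subset\mathcal D_{(x,0)}$. Since $m-1$ is odd,
\begin{equation}\label{zero}
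\tr_P\mathcal H=0\qquad\text{for all such $P$ and all $y$.}
\end{equation}

Suppose that $\mathcal D$ has rank greater than $q$. Then \eqref{zero} implies $\mathcal H=0$. The second sum in $\mathcal H$ vanishes when one argument is in $T^{1,0}M$. By the independence of the $G_{y_j}$,
\[
\di\dib y_j(L,\bar N)=0\qquad\text{for }j\le l,\ L\in T^{1,0}M,\ N\in\mathcal D|_M .
\]
Put $F=\{X\in TM:\ \di y_j(X)=0\text{ for }j\le l\}$. This is a proper subbundle of $TM$ which contains $T^\C M$, and the $(1,0)$-parts of its vectors lie in $\mathcal D$. Cartan's formula now gives $[T^\C M,F]\subset F$. This contradicts finite bracket type.

So $\mathcal D$ has rank $q$. Hence $l=c$ and $\mathcal D|_M=T^{1,0}M$, and \eqref{zero} says that $\tr_{T^{1,0}M}\di\dib y_j=0$ for every $j$.
\end{proof}

\begin{Lem}\label{sing}
Let $X$ be a complex manifold with a smooth Hermitian form $\omega$, let $A\subset X$ be a real analytic set of dimension $D$, and let $p\ge1$. Let $\mathcal S$ be the family of real analytic CR submanifolds of $X$, contained in $A$, of dimension $D$ and CR dimension $p$. Let $\mathcal P$ be the closure, in the Grassmann bundle, of the set of planes $T^{1,0}_xS$ with $S\in\mathcal S$, and let $E\subset X$ be its projection.

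Assume that $\omega$ is positive definite on the planes of $\mathcal P$ and that every $S\in\mathcal S$ is trace-free with respect to $\omega$. If $\psi$ is smooth and $\psi|_E$ has a local maximum at $x$, then $\tr_P\di\dib\psi\le0$ for some $P\in\mathcal P_x$.
\end{Lem}

\begin{proof}
Choose a Whitney stratification of $A$ by connected subanalytic, real analytic CR manifolds. We use Puiseux's theorem with parameters \cite{P84} in the following form. Let $Y$ be a stratum of dimension $D-1$. Near each point of $Y$ outside a closed nowhere dense subanalytic set, every adjacent stratum is a finite union of images of analytic maps
\begin{equation}\label{puis}
(\eta,t)\mapsto\Big(\eta,\sum_{j\ge m}a_j(\eta)t^j\Big),\qquad t>0,\quad a_m(\eta)\ne0,
\end{equation}
in coordinates in which $Y$ is the first factor. We refine the stratification so that this holds at every point of every such $Y$.

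The set $E$ is the closure of the union of the strata that belong to $\mathcal S$, so it is a union of strata. We argue by descending induction on the dimension of the stratum $Y$ that contains $x$. For $\dim Y=D$ the assertion is \eqref{smooth}.

Let $\dim Y<D$, and suppose that $\tr_P\di\dib\psi>0$ for all $P\in\mathcal P_x$. Subtracting $|\cdot-x|^4$ from $\psi$, we make the maximum strict. Choose a small closed coordinate ball $U$ around $x$ such that:
\begin{itemize}
\item $\psi<\psi(x)$ on $E\cap U\setminus\{x\}$;
\item $\di\dib\psi$ has positive trace on all planes of $\mathcal P$ over $U$;
\item $U$ meets only $Y$ and strata of higher dimension.
\end{itemize}
Let $\W$ be the intrinsic complexification of $Y$ at $x$, and let $d=\dim_\C\W$.

\smallskip
\emph{Case 1: the germ of $E$ at $x$ is not contained in $\W$.}
Shrinking $U$, we find a holomorphic function $f$ with $|f|\le1$ on $U$, which vanishes on $\W$ but is nonzero at points of $E$ arbitrarily close to $x$. At one such point $\psi$ exceeds its maximum over $E\cap bU$. So for small $\eps>0$ the function $\psi+\eps\log|f|$ attains its maximum over $E\cap U$ at an interior point of $U$ where $f\ne0$. This point lies in a higher stratum, and $\log|f|$ is pluriharmonic near it. This contradicts the inductive hypothesis.

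\smallskip
From now on $E\cap U\subset\W$. Since $Y$ is generic in $\W$, its CR dimension is $p_Y=\dim Y-d$. A $D$-dimensional submanifold of $\W$ has CR dimension at least $D-d$. Therefore
\begin{equation}\label{count}
p-p_Y\ge D-\dim Y\ge1 .
\end{equation}

\emph{Case 2: $p-p_Y\ge2$.}
Let $y=(y_1,\dots,y_c)$ be defining functions for $Y$ in $\W$, extended smoothly to $X$, and put $\varrho=|y|$. On $\W\setminus Y$,
\[
\di\dib\varrho^\beta=\beta\varrho^{\beta-2}\Big(\sum_j\di y_j\otimes\overline{\di y_j}-(2-\beta)\,\di\varrho\otimes\overline{\di\varrho}+O(\varrho)\Big).
\]
For $P\in\mathcal P$, let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $\di y|_P$. Over $x$, the kernel of this map is contained in $T^{1,0}_xY$, so its rank is at least $2$. By compactness, $\sigma_1$ is bounded above and $\sigma_2$ is bounded away from $0$ for all planes of $\mathcal P$ over a neighborhood of $x$. The trace on $P$ of the expression in parentheses is at least
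\[
\sigma_2^2-(1-\beta)\sigma_1^2-C\varrho .
\]
Thus, for some $\beta<1$ and a smaller $U$, the form $\di\dib\varrho^\beta$ has positive trace on the planes of $\mathcal P$ over $U\setminus Y$.

By the local triviality of Whitney stratifications \cite[Part I, Ch.~1]{GM88}, a normal slice to $Y$ at $x$ contains points of $E\setminus Y$ tending to $x$. On this slice $\varrho$ is comparable to the distance from $x$. Since $\beta<1$, the maximum of $\psi+\eps\varrho^\beta$ over $E\cap U$ exceeds $\psi(x)$ for every $\eps>0$. So it is not attained on $Y$, and for small $\eps$ it is not attained on $bU$. Again the inductive hypothesis is contradicted.

\smallskip
\emph{Case 3: $p-p_Y=1$.}
By \eqref{count}, $\dim Y=D-1$ and $p=D-d$. Take a branch $S\subset E$ of the form \eqref{puis}. In suitable real analytic coordinates $(\eta,s,v)$ on $\W$ we have $Y=\{s=0,\ v=0\}$, and $S$ is the graph
\[
v=F(\eta,s)=\sum_{j\ge m}b_j(\eta)s^{j/m},\qquad s>0 .
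\]
This graph is $C^1$ up to $s=0$. There its tangent space contains $TY$, and so it is generic in $\W$.

We claim that no fractional power of $s$ occurs. Near a generic real subspace, the maximal complex subspace depends smoothly on the real one. Hence the trace-free condition, applied to the functions $v_i-F_i$, is a system
\begin{equation}\label{pde}
\mathcal E[F]:=\sum_{\mu,\nu}a^{\mu\nu}\,\di_\mu\di_\nu F-a^0=0 .
\end{equation}
Here $\mu,\nu$ run over the variables $(\eta,s)$, and the scalars $a^{\mu\nu}$ and the vector $a^0$ are smooth functions of $(\eta,s,F,\nabla F)$, up to $s=0$. The coefficient of $\di_s^2F$ is $a^{ss}=\sum_a|L_as|^2$, where $L_a$ is an orthonormal frame of $T^{1,0}S$. It does not vanish at $s=0$. Otherwise the limiting complex $p$-plane would be tangent to $Y$, whereas $p>p_Y$.

Suppose that $\gamma$ is the smallest noninteger exponent whose coefficient $b(\eta)$ is not identically zero. Then $\gamma>1$. Let $F_0$ be the sum of the terms of $F$ of lower order, a polynomial in $s$. The coefficients in \eqref{pde} change by $O(s^{\gamma-1})$ when $F$ is replaced by $F_0$, and $\nabla^2F=O(1+s^{\gamma-2})$. Consequently
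\[
0=\mathcal E[F]=\mathcal E[F_0]+\gamma(\gamma-1)\,a^{ss}\,b(\eta)\,s^{\gamma-2}+o(s^{\gamma-2}).
\]
But $\mathcal E[F_0]$ is smooth up to $s=0$, so it cannot be asymptotic to a nonzero multiple of a noninteger power of $s$. This proves the claim.

Thus $F$ is analytic at $s=0$, and $S$ extends across $Y$ to a real analytic manifold $S'\subset\W$ with $x$ as an interior point. By the identity theorem, $S'\subset A$. Near $x$ the manifold $S'$ is generic in $\W$, so its CR dimension is $D-d=p$. Hence $S'\in\mathcal S$ and $S'\subset E$. Now \eqref{smooth}, applied to $S'$ at $x$, contradicts our assumption on $\psi$.
\end{proof}

We can now prove Theorem~\ref{max}. Let $J$ be the ideal of the real analytic germs at $z_o$ that vanish on $B$. Let $f=(f_1,\dots,f_m)$ be generators, and let $V\supset B$ be their zero set near $z_o$. The $f_i$ vanish on every null manifold near $z_o$. By \eqref{minor} so does $\Delta_f$, and therefore $\Delta_f\in J$. We take $V_0$, $D$ and $\Sigma$ from Lemma~\ref{stop}. On $V_0\setminus\Sigma$ put
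\[
N=T^{1,0}V\cap\Ker H .
\]

To turn $N$ into a complex tangent bundle, we lift the boundary by its complex tangent hyperplanes, as in Webster \cite{W78}. Let $X=\C^n\times\mathbb{CP}^{n-1}$, let $\pi:X\to\C^n$ be the projection, and let $\omega$ be the pullback of the metric. Let $\Gamma\subset X$ be the graph of the real analytic map $z\mapsto[\di r(z)]$ on $b\Om$. A vector $L\in T^{1,0}b\Om$ lifts to a $(1,0)$-vector tangent to $\Gamma$ exactly when $\bar L(\di r)$ is proportional to $\di r$, that is, when $L\in\Ker H$. So $\pi$ maps $T^{1,0}\Gamma$ isomorphically onto $\Ker H$ at every point, and $\omega$ is positive definite on $T^{1,0}\Gamma$.

Let $A\subset\Gamma$ be the lift of $V_0$, and let $x_o$ be the lift of $z_o$. Over $V_0\setminus\Sigma$, the space $T^{1,0}A$ is the lift of $N$. The rank of $N$ is at least $q$ and is locally constant on a dense open set. Hence there is $p\ge q$ for which $x_o$ belongs to the set $E$ of Lemma~\ref{sing}. Every member of $\mathcal S$ projects to a null manifold, so $\pi(E)\subset B$.

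It remains to check that every $S\in\mathcal S$ is trace-free. Since $\dim\Sigma<D$ and \eqref{tf} is a closed condition, we may work on a dense subset of $\pi(S)\setminus\Sigma$. There $\pi(S)$ coincides locally with $V$, and $N$ has rank $p$. We may assume that the Lie algebra generated by the real parts of the sections of $N$ has constant rank, and that $TV\cap T^\C b\Om$ is a bundle. Let $M$ be a leaf of this Lie algebra, taken near a point where it is CR.

The leaf $M$ is complex tangential. Indeed, by the Jacobi identity, the sections $Z$ of $TV\cap T^\C b\Om$ for which $[Z,\cdot]$ preserves this bundle form a Lie algebra. It contains the real parts of the sections of $N$, because $N\subset\Ker H$. Moreover $T^{1,0}M\supset N$, so $M$ has finite bracket type and Lemma~\ref{dich} applies. There are two possibilities.
\begin{itemize}
\item The complexification $\W$ of $M$ lies in $b\Om$. By \eqref{iso} it is a null manifold, so $\W\subset B\subset V$ and $T^{1,0}\W\subset N\subset T^{1,0}M$. Thus $M=\W$ is a complex manifold with $T^{1,0}M=N$.
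\item The leaf $M$ has CR dimension $q$ and is trace-free. Then again $T^{1,0}M=N$.
\end{itemize}
In both cases $\sum_a[L_a,\bar L_a]\in N\oplus\bar N$ along $M$, for an orthonormal frame $L_a$ of $N$. This is \eqref{tf} for $S$.

Suppose now that $\psi|_B$ has a local maximum at $z_o$. Then $(\psi\circ\pi)|_E$ has one at $x_o$. Lemma~\ref{sing} gives a $p$-plane in $\Ker H_{z_o}$ on which the trace of $\di\dib\psi$ is nonpositive. Since $p\ge q$, this plane contains a $q$-plane with the same property, contrary to the hypothesis. \qed

\begin{thebibliography}{GM88}
\bibitem[BF81]{BF81} E. Bedford and J. E. Forn\ae ss, \emph{Complex manifolds in pseudoconvex boundaries}, Duke Math. J. \textbf{48} (1981), 279--288.
\bibitem[DF78]{DF78} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{107} (1978), 371--384.
\bibitem[FK72]{FK72} G. B. Folland and J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Studies 75, Princeton Univ. Press, 1972.
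\bibitem[GM88]{GM88} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
\bibitem[HN00]{HN00} C. D. Hill and M. Nacinovich, \emph{A weak pseudoconcavity condition for abstract almost CR manifolds}, Invent. Math. \textbf{142} (2000), 251--283.
\bibitem[H91]{H91} L.-H. Ho, \emph{$\dib$-problem on weakly $q$-convex domains}, Math. Ann. \textbf{290} (1991), 3--18.
\bibitem[H\"o65]{Ho65} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\dib$ operator}, Acta Math. \textbf{113} (1965), 89--152.
\bibitem[KZ11]{KZ11} T. V. Khanh and G. Zampieri, \emph{Subellipticity of the $\dib$-Neumann problem on a weakly $q$-pseudoconvex/concave domain}, Adv. Math. \textbf{228} (2011), 1938--1965.
\bibitem[K79]{K79} J. J. Kohn, \emph{Subellipticity of the $\dib$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. \textbf{142} (1979), 79--122.
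\bibitem[KN65]{KN65} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.
\bibitem[N66]{N66} R. Narasimhan, \emph{Introduction to the theory of analytic spaces}, Lecture Notes in Math. 25, Springer, 1966.
\bibitem[P84]{P84} W. Paw\l ucki, \emph{Le th\'eor\`eme de Puiseux pour une application sous-analytique}, Bull. Polish Acad. Sci. Math. \textbf{32} (1984), 555--560.
\bibitem[PZ]{PZ} S. Pinton and G. Zampieri, \emph{Complex manifolds in $Q$-convex boundaries}, arXiv preprint, November 2012.
\bibitem[W78]{W78} S. M. Webster, \emph{On the reflection principle in several complex variables}, Proc. Amer. Math. Soc. \textbf{71} (1978), 26--28.
\end{thebibliography}

\end{document}
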